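\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\SL}{\mathcal{L}}
\newcommand{\SK}{\mathcal{K}}
\newcommand{\Sph}{\mathcal{S}}
\newcommand{\Cont}{\operatorname{Cont}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\id}{\operatorname{id}}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\begin{document}

\title{On the space of Legendrian unknots in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq2$, the space of standard Legendrian unknots in $\S^{2n+1}$ has elements of infinite order in infinitely many homotopy groups, and so does the isotopy class of any other Legendrian sphere. The families are given by explicit fronts and are detected by a count of polygons in the knot exterior.
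\end{abstract}
\maketitle

\noindent Let $\Lambda$ be a Legendrian sphere in a contact manifold $(M^{2n+1},\xi)$, and let $\SL(\Lambda)$ be the space of unparametrized Legendrian submanifolds that are Legendrian isotopic to $\Lambda$. Essential loops in this space are known for particular spheres, see \cite{Ka} for $n=1$ and \cite{SS} for $n\geq2$. We show that from dimension five on its topology is never finite--dimensional in $\S^{2n+1}$, whatever the sphere $\Lambda$. Call an integer $k\geq2$ {\it admissible} if either $n$ is odd and $k$ is even, or $n$ is even and $k\equiv3\pmod 4$.

\begin{theorem}\label{thm:main}
Let $n\geq2$ and let $\Lambda$ be a Legendrian sphere in a contact manifold $(M^{2n+1},\xi)$ whose universal cover embeds smoothly in $\S^{2n+1}$. Then $\pi_{k(n-1)}(\SL(\Lambda))$ contains an element of infinite order for every admissible $k$, and $\SL(\Lambda)$ is not weakly equivalent to a finite--dimensional CW complex.
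\end{theorem}

\noindent Besides the spheres, this covers $J^1\S^n$ and the cosphere bundles of complete manifolds of non--positive curvature. The basic case is the standard unknot $\Lambda_{st}=\S^{2n+1}\cap\R^{n+1}\subset\C^{n+1}$. The Legendrian great spheres form a copy of $U(n+1)/O(n+1)$ in $\SL(\Lambda_{st})$, and the Legendrian form of the Smale conjecture asks whether they account for its whole homotopy type. Fern\'andez, Mart\'inez--Aguinaga and Presas proved that they do for $n=1$ \cite[Theorem 1.5.6]{FMP}, which answered a question of Chantraine, Dimitroglou Rizell, Ghiggini and Golovko. Theorem \ref{thm:main} decides all the remaining dimensions.

\begin{corollary}\label{cor:unknot}
The inclusion $U(n+1)/O(n+1)\longrightarrow\SL(\Lambda_{st})$ is a weak homotopy equivalence only for $n=1$. For every $n\geq2$ its cokernel in rational homotopy is infinite--dimensional.
\end{corollary}

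\noindent The closest result is work in preparation by Eliashberg and Kragh, reported in \cite[Section 1.5]{FMP}, which finds in higher dimensions essential families of long Legendrian unknots that are formally contractible. We do not use it. Our families are of a different kind, since they remain essential among smooth knots, and they exist in infinitely many degrees in each fixed dimension. In $\S^5$ they occur in degrees $3,7,11,\ldots$\\

\noindent The construction is modelled on the wheel--like ribbon knots of Habiro, Kanenobu and Shima \cite{HKS}. Watanabe \cite{Wa} and Sakai--Watanabe \cite{SW} turned these into cycles of smooth long knots and studied them with configuration space integrals, and the admissible degrees are the one--loop degrees in the computation of Arone and Turchin \cite{AT}. We detect our families directly, by a parametric version of the formula expressing the Alexander polynomial through traces of powers of a Seifert matrix. See \cite{Le} for the relation between such traces and configuration space integrals in codimension two.\\

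\noindent Section \ref{sec:pre} contains the local model and the invariant. The Legendrian families are built in Section \ref{sec:fam}. In Section \ref{sec:comp} the invariant is evaluated on them, which proves Theorem \ref{thm:main} and Corollary \ref{cor:unknot}. Section \ref{sec:cont} gives a consequence for contactomorphisms.

\section{Preliminaries}\label{sec:pre}

\noindent Throughout, $n\geq2$, $N=2n+1$, $k\geq2$ and $d=k(n-1)$. The indices $i,j,l$ are read modulo $k$.

\subsection{Doubles}\label{ssec:double}
Give $\R^N$ the coordinates $(q,p,z)\in\R^n\times\R^n\times\R$ and the contact form $dz-p\,dq$, and write $q=(q_1,q')$, $p=(p_1,p')$. We use the standard doubling of a front along cusp edges.

\begin{definition}
Let $\Omega$ be an $n$--manifold with boundary, $q:\Omega\longrightarrow\R^n$ an immersion and $h$ a function on $\Omega$. Let $g$ be a defining function, that is, $g>0$ in the interior while $g=0$ and $dg\neq0$ along $\partial\Omega$. Set $V=\{(x,u)\in\Omega\times\R:u^2\leq g(x)\}$ and
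$$\iota:V\longrightarrow\R^N,\qquad\iota(x,u)=\Big(q,\ \nabla h+\frac32u\nabla g,\ h+ug\Big),$$
where gradients are taken in the coordinates $q$. The double of $(\Omega,h,g)$ is $\iota(\partial V)$.
\end{definition}

\noindent The map $\iota$ is affine in $u$ with non--zero derivative $(0,\frac32\nabla g,g)$, so it is an immersion. On $\partial V=\{u^2=g\}$ both $dz$ and $p\,dq$ equal $dh+3u^2du$, hence the double is Legendrian. The map $\iota$ can only identify points lying over distinct $x,x'\in\Omega$, and only if the vertical segments
$$J_x=\{q(x)\}\times[h(x)-g(x)^{3/2},\,h(x)+g(x)^{3/2}]\subset\R^n\times\R$$
and $J_{x'}$ meet.\\

\noindent Let $\Lambda_0$ be the double of $\Omega_0=\{q_1\leq0\}$ with $h=0$ and $g=-q_1$. Denote by $\SL_c$ the space of Legendrians obtained from $\Lambda_0$ by compactly supported isotopies. The contact dilations $(q,p,z)\longmapsto(t^2q,tp,t^3z)$ preserve $\Lambda_0$, and any two germs of Legendrian submanifolds at a point are contactomorphic \cite[Section 2.5]{Ge}. Thus a compact family in $\SL_c$ can be shrunk and {\it implanted} near a point of any Legendrian $\Lambda$.\\

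\noindent Put $u=-2p_1/3$. The functions $(u,q')$ and $w=(-q_1-u^2,\,p',\,z+uq_1)$ identify $\R^N$ with $\R^n\times\R^{n+1}$. They take $\Lambda_0$ to $\R^n\times\{0\}$ and the corresponding $\iota(V)$ to the half--space $\R^n\times\R_{\geq0}\,y_*$, where $y_*=(1,0,\ldots,0)\in\S^n$. These will be called the {\it linear coordinates}.

\subsection{Long knots}
In linear coordinates write $\S^N=\R^N\cup\{\infty\}$ and $\S^n_0=(\R^n\times\{0\})\cup\{\infty\}$. Let $\Sph$ be the space of submanifolds of $\S^N$ diffeomorphic to $\S^n$. It is connected, by Wu's theorem that any two embeddings of $\S^n$ in $\R^{2n+1}$ are isotopic for $n\geq2$ \cite{Wu}. Let $\Sph_*\subset\Sph$ consist of the spheres tangent to $\S^n_0$ at $\infty$. The space of {\it long knots} $\SK\subset\Sph_*$ consists of those equal to $\S^n_0$ outside a compact subset of the open unit ball.\\

\noindent The inclusion $\SK\subset\Sph_*$ is a weak equivalence. Indeed, near $\infty$ a compact family in $\Sph_*$ consists of graphs over $\S^n_0$. These can be cut off, and a dilation then brings the family into $\SK$. Likewise, a dilation turns a compact family in $\SL_c$ into a family in $\SK$.\\

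\noindent We compare $\SK$ with $\Sph$ by recording a point and a frame, as in \cite{Bu}. Set
$$\Sph'=\{(F,K)\in O(N+1)\times\Sph:F^{-1}K\in\Sph_*\}.$$
The projection $\Sph'\longrightarrow\Sph$ is a fibre bundle. Its fibre over $K$ is the compact manifold of orthonormal frames of $\S^N$ based on $K$ and adapted to $K$.

\begin{lemma}\label{lem:long}
If $x\in\pi_d(\SK)$ is non--zero, then its image in $\pi_d(\Sph)$ does not come from $\pi_d(O(N+1))$ under the orbit map $F\longmapsto F\S^n_0$. In particular it is non--zero.
\end{lemma}
\begin{proof}
The map $(F,K)\longmapsto(F,F^{-1}K)$ identifies $\Sph'$ with $O(N+1)\times\Sph_*$. The fibre over $\S^n_0$ becomes $G\times\{\S^n_0\}$, where $G=O(n+1)\times O(n+1)$ is the stabilizer of $\S^n_0$. Hence in the exact sequence
$$\pi_d(G)\longrightarrow\pi_d(O(N+1))\oplus\pi_d(\SK)\longrightarrow\pi_d(\Sph)$$
the first map takes values in the first summand.
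\end{proof}

\subsection{Polygons in the exterior}\label{ssec:inv}
Let $\{K_b\}_{b\in B}$ be a smooth family of long knots over a compact manifold $B$. The exterior $E_b$ is the closed ball of radius $2$ minus a thin open tubular neighbourhood of $K_b$. The exteriors form a bundle $E\subset B\times\R^N$, and $\partial E$ will denote its fibrewise boundary. Each $E_b$ contains
$$A=\{(0,ry):y\in\S^n,\ 3/2\leq r\leq2\}\quad\mbox{and}\quad S=\{(0,3y/2):y\in\S^n\}.$$
The knot has codimension at least $3$, so $E_b$ is simply connected. By Alexander duality the inclusion of the meridian $S\subset E_b$ is a homotopy equivalence.

\begin{definition}
A retraction of $E$ is a fibre--preserving homotopy $H_t:E\longrightarrow E$ such that $H_0=\id$, $H_1(E)\subset B\times S$, $H_t(E)\cap\partial E=\emptyset$ for $t>0$, and every point of $A$ stays on its radial segment in $A$. Its angle $\theta:E\longrightarrow\S^n$ is defined by $H_1(x)=(0,3\theta(x)/2)$.
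\end{definition}

\begin{lemma}\label{lem:retr}
Retractions exist, and one given over $\partial B$ extends over $B$. Any map $\theta:E\longrightarrow\S^n$ with $\theta(0,ry)=y$ on $B\times A$ is the angle of a retraction.
\end{lemma}
\begin{proof}
All the groups $\pi_*(E_b,S)$ vanish. Hence a fibrewise deformation into $B\times S$ which is given on $B\times A$ and over $\partial B$ extends to $E$. To avoid $\partial E$, compose it with a small push along a collar, radial on $A$ and trivial for $t=0$ and over $\partial B$. For the last assertion take any retraction $H'$, with angle $\theta'$. Then $\theta\circ H'_{1-t}$ is a homotopy from $\theta'$ to $\theta$ relative to $B\times A$, and we append it to $H'$.
\end{proof}

\noindent Fix distinct points $y_1,\ldots,y_k\in\S^n$ and let $R_j=\{(0,ry_j):r>0\}$. Given a retraction, choose $t_0>0$ such that $\theta(H_t(x'))\neq y_j$ whenever $\theta(x')=y_{j+1}$ and $t\leq t_0$. Then choose $\lambda:E\longrightarrow[0,1]$ equal to $1$ on $\partial E$, with support disjoint from $H_t(E)$ for all $t\geq t_0$. For $x,x'$ in the same fibre define
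$$\Phi(x,x')=x-H_{\lambda(x)}(x')\in\R^N.$$

\begin{lemma}\label{lem:phi}
On the set of pairs with $\theta(x)=y_j$ and $\theta(x')=y_{j+1}$ the following hold.
\begin{itemize}
\item[1)] $\Phi$ does not vanish, and it is homotopic to $x-x'$ through non--vanishing maps.
\item[2)] If $x\in\partial E$ or $x'\in A$, then $\Phi(x,x')\notin R_{j+1}$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $0\leq t\leq\lambda(x)$. If $t\leq t_0$, the points $x$ and $H_t(x')$ have different angles. If $t>t_0$, then $x$ lies in the support of $\lambda$ and $H_t(x')$ does not. This proves 1). In both cases of 2) we have $H_{\lambda(x)}(x')=(0,ry_{j+1})$ with $r\geq3/2$. Then $\Phi(x,x')\in R_{j+1}$ would force $x\in A$ and $\theta(x)=y_{j+1}$.
\end{proof}

\noindent Suppose now that $B$ is closed, oriented and of dimension $d$. The fibre product $E^k_B\subset B\times(\R^N)^k$ is a compact oriented manifold of dimension $d+kN=3nk$. A {\it polygon} is a point $(x_1,\ldots,x_k)\in E^k_B$ satisfying
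\begin{equation}\label{eq:poly}
\theta(x_j)=y_j,\qquad\Phi(x_j,x_{j+1})\in R_{j+1},\qquad j=1,\ldots,k.
\end{equation}
These are cooriented conditions of total codimension $k(n+2n)=3nk$. By Lemma \ref{lem:phi} the polygons form a compact subset of the interior of $E^k_B$. So their algebraic number $I_k\in\Z$ is defined: it is the pull--back of the Thom class of $\prod_j(\{y_j\}\times R_{j+1})\subset(\S^n\times\R^N)^k$, evaluated on the fundamental class.

\begin{lemma}\label{lem:bord}
The number $I_k$ defines a homomorphism $\Omega^{SO}_d(\SK)\longrightarrow\Z$.
\end{lemma}
\begin{proof}
Let the family extend over a compact oriented $(d+1)$--manifold. The exterior extends, and so does the retraction by Lemma \ref{lem:retr}. After decreasing $t_0$, which only changes $\lambda$ by a linear homotopy through functions for which Lemma \ref{lem:phi} holds, $\lambda$ extends too. The solutions of (\ref{eq:poly}) again form a compact set away from the fibrewise boundary, so their algebraic number over the boundary of the base is zero. Applied to $B\times[0,1]$, this also shows that $I_k$ does not depend on the tubular neighbourhood, on $H$ or on $\lambda$.
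\end{proof}

\section{Spheres in $\SL(\Lambda)$}\label{sec:fam}

\noindent The family is first defined over the $d$--manifold
$$T=\{\sigma=(\sigma_1,\ldots,\sigma_k):\ \sigma_i=(s_i,v_i)\in\R\times\R^{n-1},\ |\sigma_i|=2\}\cong(\S^{n-1})^k.$$

\subsection{Plates and arches}
In the front space $\R^n\times\R$ choose disjoint boxes $Q_1,\ldots,Q_k\subset\{q_1>0\}$, each a translate in $q$ of $[-4,4]^n\times[-100,4]$. In each box we use the translated coordinates. Place in $Q_i$ two {\it plates} and an {\it arch},
$$P_i^\pm=\{|q|\leq3,\ z=\pm2\},\qquad\{|q_1|\leq4,\ |q'|\leq\varepsilon,\ z=-6q_1^2\}.$$
Join the rim of each plate to $\partial\Omega_0\times\{0\}$ by an arc in $\{q_1\geq0\}$. The arc leaves its box horizontally and radially, and it reaches $\Omega_0$ horizontally. The arc of $P_i^-$ does not enter a box again. The arc of $P_i^+$ does so once, crossing $Q_{i+1}$ along the core $\{q'=0\}$ of the arch. Since $n+1\geq3$, generic arcs of this kind are embedded, pairwise disjoint and nowhere vertical.\\

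\noindent Thicken the arcs to narrow $n$--dimensional bands which are locally graphs over $\R^n$ and contain the arches. The plate $P_i^\pm$ together with its band is the {\it arm} $W_i^\pm$. Thus the arch of $Q_i$ is part of $W^+_{i-1}$. Attaching the arms to $\Omega_0$ and rounding corners gives an abstract manifold $\Omega$, diffeomorphic to a half--space, with an immersion $q$ and a height function $h$. For $\sigma\in T$ let $h_\sigma$ equal $h$ away from the arches, and on the arch of $Q_i$ let
\begin{equation}\label{eq:h}
h_\sigma(q)=-6q_1^2+\chi(q_1)\,(s_i+v_i\cdot q').
\end{equation}
Here $\chi:\R\longrightarrow[0,1]$ is supported in $(-2,2)$ and equals $1$ on $[-1,1]$.\\

\noindent Choose a defining function $g$ on $\Omega$ with $g=-q_1$ outside a compact set, $g\leq1$ on the plates, and $g=1$ on the part $\{|q|\leq2\}$ of each plate. Taking it small along the bands, we ensure for every $\sigma$ that
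\begin{itemize}
\item[$(*)$] two segments $J_x$, $J_{x'}$ with $x\neq x'$ can meet only if one point lies in an arch and the other in a plate of the same box.
\end{itemize}

\noindent Each arm can be withdrawn into $\Omega_0$ within itself, independently of the other arms. This gives domains $\Omega_\ell\subset\Omega$, for $\ell=(\ell_i^\pm)\in[0,1]^{2k}$, in which $W_i^\pm$ is whole if $\ell_i^\pm=1$ and absent if $\ell_i^\pm=0$. Choose defining functions $g_\ell\leq g$ for them, with $g_\ell=g$ on the whole arms and outside a compact set, and with $g_{(1,\ldots,1)}=g$. Property $(*)$ persists, because the segments only shrink. Finally, multiply all the $g_\ell$ by a function with values in $(0,1]$, equal to $1$ on $\Omega_0$ and on the plates and to a constant $\delta$ on the arches. Denote by $\iota_{\sigma,\ell}$ the immersion associated to $(\Omega_\ell,h_\sigma,g_\ell)$ and by $\Lambda_{\sigma,\ell}$ the double. We omit $\ell$ when all the arms are whole.

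\subsection{Embeddedness}
We check at the same time that the doubles are embedded and that they bound embedded manifolds. Over $\{|q|\leq2\}$ the two plates of $Q_i$ contribute to $\iota_\sigma(V)$ the slabs $\{p=0,\ 1\leq|z|\leq3\}$. Write $r=|(z,p')|$. Remove from the slabs the two balls $\{|q|^2+(r-2)^2<1/4\}$, and join the resulting boundary spheres by the tube
\begin{equation}\label{eq:tube}
\{|q|^2+(r-2)^2=1/4,\quad p_2\geq0,\quad p_m=0\mbox{ for }m\neq2\}\cong\S^n\times[0,\pi].
\end{equation}
The second factor is the polar angle of the half--plane $(z,p_2)$. Let $Y_i$ be the part of $\iota_\sigma(V)$ over $P_i^+\cup P_i^-$, modified in this way. It does not depend on $\sigma$, and it contains the part of $\Lambda_\sigma$ over both plates.

\begin{lemma}\label{lem:emb}
If $\varepsilon$ and then $\delta$ are small enough, then for all $\sigma$ and $\ell$ the image of $\iota_{\sigma,\ell}$ over the arch of $Q_i$ is disjoint from $Y_i$. If $s_i\leq0$, it also lies in $\{z<1\}$.
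\end{lemma}
\begin{proof}
This image is as close as we please to the arc $c_{\sigma_i}$ given by the $1$--jet of (\ref{eq:h}) along $q=(t,0)$. The arc lies in $\{z\leq0\}$ if $s_i\leq0$. For $|t|\geq1$ it lies in $\{z\leq-4\}$, whereas $z\geq-3$ on $Y_i$. For $|t|\leq1$ it is
\begin{equation}\label{eq:arc}
q=(t,0),\qquad p=(-12t,v_i),\qquad z=s_i-6t^2.
\end{equation}
Over $\{|q|\leq2\}$ the set $Y_i$ is contained in $\{p_1=0,\ |q|^2+(r-2)^2\geq1/4\}$. The arc (\ref{eq:arc}) has $p_1=0$ only at $t=0$, where $q=0$ and $r=2$. The statement follows by compactness.
\end{proof}

\noindent By $(*)$ and Lemma \ref{lem:emb}, the Legendrian $\Lambda_{\sigma,\ell}$ is embedded as soon as each $i$ satisfies one of the conditions
\begin{equation}\label{eq:allowed}
\ell^+_{i-1}=0;\qquad\quad\ell_i^-=\ell_i^+=1;\qquad\quad\ell_i^-=1\mbox{ and }s_i\leq0.
\end{equation}
In particular every $\Lambda_\sigma$ is embedded.

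\subsection{From the product to a sphere}
Take $(-2,0)$ as the base point of each factor of $T$. Let $T'\subset T$ be the set of points with at least one coordinate at the base point, so that $T/T'\cong\S^d$.

\begin{lemma}\label{lem:sphere}
The Legendrians $\Lambda_\sigma$ belong to $\SL_c$, and the restriction of $\sigma\longmapsto\Lambda_\sigma$ to $T'$ is null--homotopic in $\SL_c$.
\end{lemma}
\begin{proof}
If one arch is low, the plate above it can be withdrawn. Its arm takes away the arch of the next box, and so on around the cycle. To do this continuously in $\sigma$, choose a continuous function $\kappa$ on the sphere of radius $2$, with values in $[0,k]$, equal to $0$ at the base point and to $k$ on $\{s\geq0\}$. For $\sigma\in T'$ put
$$\tau_i=\min_{0\leq m<k}\big(\kappa(\sigma_{i-m})+m\big)\in[0,k-1].$$
If $s_i\geq0$ the minimum is attained at some $m\geq1$, and thus $\tau_i\geq\tau_{i-1}+1$.

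During the time interval $[0,k]$ keep all $\ell_i^-=1$, and let $\ell_i^+$ decrease linearly from $1$ to $0$ on $[\tau_i,\tau_i+1]$. Whenever $\ell_i^+<1$ and $s_i\geq0$ we have $\ell^+_{i-1}=0$, so (\ref{eq:allowed}) holds at all times. At time $k$ no arch is left and the Legendrian is independent of $\sigma$. Withdraw the arms $W_i^-$ and interpolate the defining function linearly to $-q_1$. This homotopy ends at $\Lambda_0$. The first assertion follows because $T$ is connected.
\end{proof}

\noindent By homotopy extension, the family $\{\Lambda_\sigma\}$ is homotopic to the composition of the collapse $T\longrightarrow\S^d$ with a based map $\S^d\longrightarrow\SL_c$. Let $x_k\in\pi_d(\SL_c)$ be the class of such a map.

\section{Linking numbers in families}\label{sec:comp}

\noindent We now regard $\{\Lambda_\sigma\}_{\sigma\in T}$ as a family of long knots and count its polygons. The points $y_1,\ldots,y_k$ will be taken close to $y_*$.

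\begin{proposition}\label{prop:count}
If $k$ is admissible, the family $\{\Lambda_\sigma\}_{\sigma\in T}$ has $I_k=\pm2k$.
\end{proposition}

\noindent Insert the tube (\ref{eq:tube}) into $\iota_\sigma(V)$ in every box and round the corners. By $(*)$ and Lemma \ref{lem:emb} the result is an embedded manifold $\Sigma_\sigma$ with boundary $\Lambda_\sigma$. It is the standard half--space outside a compact set, and it moves with $\sigma$ only over the arches.

\begin{lemma}\label{lem:frame}
The manifolds $\Sigma_\sigma$ have normal framings which are standard outside a compact set, depend only on $\sigma_i$ over the arch of $Q_i$, and are independent of $\sigma$ elsewhere.
\end{lemma}
\begin{proof}
Formula (\ref{eq:h}) defines an immersion $\iota_\sigma$ for all $|\sigma_i|\leq2$. The manifold $V$ is a half--space, and its orientation by $(q,u)$ agrees with the orientation by $(q,z)$ on every slab. Hence $\iota_0$ has a normal framing which is standard at infinity and equals one fixed frame of the $p$--space on all the slabs. We may take this frame to consist of the vectors $\pm\partial_{p_m}$. Transport the framing along the rays in each $\sigma_i$. It remains to extend it over the tubes. In the $(q,z,p_2)$--space, the perforated slabs and the tube are part of the boundary of the union of $\{p_2\leq0\}$ with a solid handle. Its outward normal extends $\partial_{p_2}$, and the other vectors are kept constant.
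\end{proof}

\noindent The intersections of the $\Sigma_\sigma$ with the exteriors form a trivial bundle $T\times\Sigma$, where $\Sigma$ is the connected sum of $k$ copies of $\S^1\times\S^n$ minus an open ball. Let $b_i\cong\S^n$ be the middle cross--section of the $i$--th tube. Let $a_i$ be a circle running once through that tube and closing up along the cores of $W_i^+$ and $W_i^-$. These cycles are a basis of the reduced homology of $\Sigma$, the circle $a_i$ meets $b_i$ once, and it misses the other $b_l$. The dual classes $\alpha_i\in H^1(\Sigma)$ and $\beta_i\in H^n(\Sigma)$ lift uniquely to $H^*(\Sigma,\partial\Sigma)$, and $\int_\Sigma\alpha_i\beta_l=\pm\delta_{il}$. Together with the top class $\omega$, the lifts are a basis of $H^*(\Sigma,\partial\Sigma)$.\\

\noindent Apply the Pontryagin--Thom construction to the framing of Lemma \ref{lem:frame}. It gives a map $\theta:E\longrightarrow\S^n$, equal to $w/|w|$ outside the unit ball, whose fibres over the points near $y_*$ are parallel copies of $T\times\Sigma$. By Lemma \ref{lem:retr} it is the angle of a retraction. The equations $\theta(x_j)=y_j$ cut out $T\times\Sigma^k$ transversely in $E^k_T$. Therefore
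\begin{equation}\label{eq:trace}
I_k=\pm\int_{T\times\Sigma^k}\ \prod_{j=1}^k\gamma_j(x_j,x_{j+1}),
\end{equation}
where $\gamma_j\in H^{2n}(T\times\Sigma\times\Sigma,\,T\times\partial\Sigma\times\Sigma)$ is the pull--back by $\Phi$ of the Thom class of $R_{j+1}\subset\R^N\setminus\{0\}$. Here the two factors $\Sigma$ are the copies over $y_j$ and $y_{j+1}$.

\begin{lemma}\label{lem:gauss}
For suitable generators $e_i\in H^{n-1}(T)$ of the cohomology of the factors of $T$, set
$$f(x,x')=\sum_{i=1}^ke_i\,\alpha_{i-1}(x)\,\beta_i(x').$$
Then every $\gamma_j(x,x')$ in (\ref{eq:trace}) can be replaced by $f(x,x')-f(x',x)$.
\end{lemma}
\begin{proof}
Expand $\gamma_j$ by the K\"unneth formula. By Lemma \ref{lem:phi}, 2), it restricts to zero when $x'$ is a point of $A$. So all its terms have positive degree in $x'$. Consequently the terms of $\gamma_{j+1}$ containing $\omega(x_{j+1})$ do not contribute to (\ref{eq:trace}). The remaining terms of each $\gamma_j$ are determined by its image in absolute cohomology. By Lemma \ref{lem:phi}, 1), this image is the pull--back of the generator of $H^{2n}(\S^{2n})$ by the Gauss map $(x-x')/|x-x'|$. We evaluate it on products of cycles.

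The spheres $b_l$ do not move. The circle $a_{i-1}$ depends only on $\sigma_i$, and only along the arc $c_{\sigma_i}(t)$, $|t|\leq2$. These arcs have fixed ends and sweep out an $n$--cycle $Z_i$. The rest of the circle does not contribute to the degree of a Gauss map in which $\sigma_i$ is one of the variables.

It follows that the coefficient of $\alpha_{i-1}(x)\beta_l(x')$ is, up to sign, $e_i$ times the linking number of $Z_i$ and $b_l$. The sphere $b_l$ bounds the disc
$$\{|q|^2+(p_2-2)^2\leq1/4,\quad z=0,\quad p_m=0\mbox{ for }m\neq2\}$$
over $Q_l$. For $l\neq i$ this disc misses $Z_i$. For $l=i$, formula (\ref{eq:arc}) shows that $Z_i$ meets it only at its centre, and transversely. Choosing the sign of $e_i$, these terms add up to $f(x,x')$.

In the same way, the only terms of type $\beta(x)\alpha(x')$ come from the pairs $(b_i,a_{i-1})$. These two cycles are disjoint in $\Sigma$, so it is irrelevant on which parallel copies they are taken. Exchanging $x$ and $x'$ composes the Gauss map with the antipodal map of $\S^{2n}$, which has degree $-1$. Hence these terms add up to $-f(x',x)$.

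The coefficient of $\alpha_{i-1}(x)\alpha_{l-1}(x')$ lies in $H^{2n-2}(T)$ and is pulled back from the factors $i$ and $l$. It vanishes for $i=l$ by degree. For $i\neq l$ it is given by the linking number of $Z_i$ and $Z_l$, which is zero because they lie over disjoint boxes.

There remain the terms of type $\beta(x)\beta(x')$. In a monomial with non--zero integral, each of the $k$ variables carries one class $\alpha$ and one class $\beta$. Each of the $k$ factors $\gamma_j$ supplies at most one $\alpha$, so it must supply exactly one. Thus these terms do not contribute.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
Expand the product of the classes $f(x_j,x_{j+1})-f(x_{j+1},x_j)$. Each variable must carry one $\alpha$ and one $\beta$, so either the first summand is chosen for every $j$ or the second one is. Put $\Pi=\prod_jf(x_j,x_{j+1})$. Its factors have even degree and commute. Hence the second choice gives $(-1)^k\rho^*\Pi$, where $\rho$ reverses the order of the factors of $\Sigma^k$. Since $\dim\Sigma=n+1$, we obtain
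$$I_k=\pm\Big(1+(-1)^{k+(n+1)k(k-1)/2}\Big)\int_{T\times\Sigma^k}\Pi.$$
The monomials of $\Pi$ with non--zero integral are
$$\Pi_m=\prod_{j=1}^ke_{m+j}\,\alpha_{m+j-1}(x_j)\,\beta_{m+j}(x_{j+1}),\qquad m\in\Z/k,$$
and each integrates to $\pm1$. They are permuted transitively by the cyclic shift of $\Sigma^k$, whose degree is $(-1)^{(n+1)(k-1)}$. For admissible $k$ both $(n+1)(k-1)$ and $k+(n+1)k(k-1)/2$ are even. Thus $\int\Pi=\pm k$ and $I_k=\pm2k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $k$ be admissible and let $\bar x_k\in\pi_d(\SK)$ be the image of $x_k$. The manifold $T$ bounds and the collapse $T\longrightarrow\S^d$ has degree one, so the collapse is bordant to the identity in $\Omega^{SO}_d(\S^d)=\Omega^{SO}_d\oplus\Z$. Lemma \ref{lem:bord} and Proposition \ref{prop:count} give $I_k(\bar x_k)=\pm2k$. Hence $\bar x_k$ has infinite order. Its Hurewicz image in $H_d(\SK;\Q)$ is also non--zero. Otherwise a multiple of $\bar x_k$ would be null--bordant, because rational framed bordism is rational homology.

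Suppose first that $M\subset\S^N$, and implant $x_k$ in a small ball centred on $\Lambda$. By Wu's theorem, a diffeomorphism of $\S^N$ takes $\Lambda$ to $\S^n_0$. By uniqueness of tubular neighbourhoods, after a further diffeomorphism of the pair $(\S^N,\S^n_0)$ the chart used for the implantation is the standard one in linear coordinates. The map $\SL(\Lambda)\longrightarrow\Sph$ then sends the implanted class to the image of $\bar x_k$, which has infinite order by Lemma \ref{lem:long}.

Let $\SL'\longrightarrow\SL(\Lambda)$ be the pull--back of $\Sph'\longrightarrow\Sph$. The implanted family is constant near $\infty$, so it lifts to $\SL'$ with $F=\id$, and the projection $\SL'\longrightarrow\Sph_*$ sends the lift to $\bar x_k$. Hence $H_{k(n-1)}(\SL';\Q)\neq0$ for all admissible $k$. The fibre of $\SL'$ is a compact manifold, so this would be impossible if $\SL(\Lambda)$ were weakly equivalent to a finite--dimensional complex.

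In general, the pairs formed by an element of $\SL(\Lambda)$ and a lift of it to the universal cover $\widetilde M\subset\S^N$ constitute a covering space of $\SL(\Lambda)$. It maps to $\Sph$, and its components have the same homotopy groups as $\SL(\Lambda)$ in degrees $d\geq2$. The two previous paragraphs apply to one of these components.
\end{proof}

\noindent The rational homotopy of $U(n+1)/O(n+1)$ is concentrated in finitely many degrees, so Corollary \ref{cor:unknot} follows.

\section{Contactomorphism groups}\label{sec:cont}

\noindent Let $\xi$ be any contact structure on $\S^N$, let $\Lambda$ be a Legendrian sphere, and let $\Cont(\S^N,\xi;\Lambda)$ be the group of contactomorphisms that map $\Lambda$ to itself. By the isotopy extension theorem \cite[Section 2.6]{Ge}, applied with parameters, the action on $\Lambda$ gives an exact sequence
$$\pi_d(\Cont(\S^N,\xi))\longrightarrow\pi_d(\SL(\Lambda))\stackrel{\partial}{\longrightarrow}\pi_{d-1}(\Cont(\S^N,\xi;\Lambda)).$$
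We show that the implanted classes survive under $\partial$ by comparing with $\Diff(\S^N)$. The same scheme is used in \cite{CP} for the fibration over the space of contact structures.

\begin{corollary}
Let $n\geq2$. For every admissible $k$, the group $\pi_{k(n-1)-1}(\Cont(\S^{2n+1},\xi;\Lambda))$ contains an element of infinite order.
\end{corollary}
\begin{proof}
Identify $\Lambda$ with $\S^n_0$ as above. If $\partial x_k$ had finite order, the image in $\pi_d(\Sph)$ of a non--zero multiple of $\bar x_k$ would come from $\pi_d(\Diff(\S^N))$. Evaluation of the derivative at a point splits this group as $\pi_d(O(N+1))\oplus\pi_d(\Diff_c(U))$, where $U$ is any open round ball. Take $U$ disjoint from $\S^n_0$. Then the second summand maps to zero in $\pi_d(\Sph)$, and the multiple of $\bar x_k$ comes from $\pi_d(O(N+1))$. This contradicts Lemma \ref{lem:long}.
\end{proof}

\end{document}
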